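\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks

\newtheorem{Th}{Theorem}[section]
\newtheorem{propo}[Th]{Proposition}
\newtheorem{lem}[Th]{Lemma}
\newtheorem{cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[Th]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\lam}{\lambda}
\newcommand{\vfi}{\varphi}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\im}{Im}
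\DeclareMathOperator{\diag}{diag}

\title{The Local Single Ring Theorem at all points and all scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A=UTV$, where $U,V$ are independent $N\times N$ Haar unitary matrices and $T$ is deterministic. Without any hypothesis on $T$, we prove that each linear eigenvalue statistic $\sum_i f(\lam_i)$ of $A$ differs from its single ring prediction by at most $\|\Delta f\|_{L^1}+\|\nabla f\|_{L^2}$ in quadratic mean. The Local Single Ring Theorem therefore holds at every point of the plane, edges and origin included, on every scale $\eps_N\gg N^{-1/2}$, with an error of a bounded number of eigenvalues. It was known in the bulk, on scales $N^{-1/2+\epsilon}$. We also prove an exponential tail bound, and we show that on the scale $N^{-1/2}$, where the local law breaks down, the eigenvalues have the local statistics of the Ginibre ensemble, in the bulk and at both edges.
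\end{abstract}

\maketitle

\section*{Introduction}

Let $T$ be a deterministic $N\times N$ matrix and let $U,V$ be independent Haar-distributed unitary matrices. Then $A=UTV$ is uniformly distributed among the matrices with the same singular values as $T$. Suppose that $\|T\|$ is bounded and that the empirical law $\nu_T$ of these singular values tends to $\nu$. The Single Ring Theorem of Guionnet, Krishnapur and Zeitouni \cite{GKZ} says that the empirical law of the eigenvalues $\lam_1,\ldots,\lam_N$ of $A$ tends to a radial law $\mu^\nu$, computed by Haagerup and Larsen \cite{HL}. Its support is the ring
\begin{equation}\label{ring}
\{a_\nu\le |z|\le b_\nu\},\qquad a_\nu^{-2}:=\int t^{-2}\,\ud\nu(t),\qquad b_\nu^2:=\int t^2\,\ud\nu(t).
\end{equation}
The technical assumptions of \cite{GKZ} were removed step by step in \cite{RV,BD,BES,HZ}.

A \emph{local} version of this theorem counts the eigenvalues in a disc whose radius $\eps_N$ tends to $0$. The first one is due to Benaych-Georges \cite{BG}, for $\eps_N=(\log N)^{-1/4+\epsilon}$ and a center in the open ring. Bao, Erd\H{o}s and Schnelli \cite{BES} reached $\eps_N=N^{-1/2+\epsilon}$, with an error of $N^\epsilon$ eigenvalues, for unitary and orthogonal Haar matrices. Ho and Zhong \cite{HZ} extended the unitary case to deformations of $A$. In these local laws, $\|T\|$ is bounded, the ring is not degenerate, and the disc stays at a fixed distance from the edges. This last restriction also excludes the origin when $a_\nu=0$.

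Here we remove these restrictions, as well as the factors $N^\epsilon$. We prove that for every $N\ge2$, every $T$ and every real $f\in\mathcal C_c^2(\C)$,
\begin{equation}\label{intro}
\bigg\|\sum_{i=1}^Nf(\lam_i)-N\int f\,\ud\mu^{\nu_T}\bigg\|_{L^2(\p)}\ \le\ \|\Delta f\|_{L^1}+\|\nabla f\|_{L^2}.
\end{equation}
The right-hand side is invariant under translations and dilations of $f$. Hence the local law holds everywhere as soon as $\eps_N\gg N^{-1/2}$. This condition is sharp: we prove that on the scale $N^{-1/2}$ the spectrum has a random limit, which is the bulk or edge Ginibre process. Such limits were known for bi-unitarily invariant models with determinantal eigenvalues (see e.g.\ \cite{LW}), but not, as far as we know, for general prescribed singular values.

Let us compare the methods. In \cite{BG,BES,HZ}, $\log|\det(A-z)|$ is estimated through a local law for the singular values of $A-z$ and the bound of Rudelson and Vershynin \cite{RV} on the smallest one. This relies on the stability of subordination equations, which deteriorates at the edges. We work instead with the diagonal of the QR decomposition of $A$. Its law is given by a formula of Gelfand and Naimark \cite{GN}, and it determines the law of the eigenvalues. We take this last fact from Kieburg and K\"osters \cite{KK}. Related ideas appear in the works of Kostlan \cite{Kos} and of Dedieu and Shub \cite{DS}, and exact formulas for the mean eigenvalue density are in \cite{WF,AK}. We add three ingredients, valid for all $N$.
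\begin{itemize}
\item The logarithm of each diagonal entry is, up to an explicit convolution, an order statistic of independent logistic variables. This gives the mean of $\sum_if(\lam_i)$.
\item The diagonal entries are ordered in likelihood ratio and pairwise negatively dependent. This gives the variance of the radial part of $f$.
\item For each other Fourier mode of $f$, a telescoping sum bounds the variance by the Dirichlet energy.
\end{itemize}

\medskip
\noindent{\bf Organization of the article:} The results are stated in Section \ref{sec:main}. Section \ref{sec:key} is devoted to the key Proposition \ref{key} on the QR decomposition. We estimate the log-determinant in Section \ref{sec:det}, prove the local law in Section \ref{sec:local} and study the scale $N^{-1/2}$ in Section \ref{sec:univ}. The appendix contains three auxiliary lemmas.

\medskip
\noindent{\bf Notation:} Throughout, $N\ge2$ and $x_1,\ldots,x_N$ are the \emph{squared} singular values of $T$. We set
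$$\mu_A:=\frac1N\sum_i\delta_{\lam_i},\qquad \nu_T:=\frac1N\sum_i\delta_{\sqrt{x_i}}.$$
In subscripts and superscripts, $T$ stands for $\nu_T$, as in $\mu^T,a_T,b_T$. We write $e_n$ for the $n$-th elementary symmetric polynomial, $x^{(i)}$ for the list $(x_j)_{j\ne i}$, $\cV(z)=\prod_{j<k}(z_k-z_j)$ for the Vandermonde determinant and $\mathrm B$ for the Beta function. Norms of functions and $\ud^2z$ refer to the Lebesgue measure of $\C$. Finally, $\E[X;\mathcal E]:=\E[X\one_{\mathcal E}]$, and $X_N\ll Y_N$ means that $X_N/Y_N\to0$.

\section{Main results}\label{sec:main}

\subsection{The single ring law}
We recall the description of $\mu^\nu$ from \cite{HL,HS}, which we use as its definition. If $\nu=\delta_t$, then $\mu^\nu$ is the uniform law on $\{|z|=t\}$. For any other probability measure $\nu$ on $[0,\infty)$ and $w>0$, put
$$q_\nu(w):=\int\frac{w}{w+t^2}\,\ud\nu(t),\qquad r_\nu(w)^2:=\frac{w(1-q_\nu(w))}{q_\nu(w)}.$$
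With $\chi(t):=w/(w+t^2)$, differentiation gives $\ud\log r_\nu^2=\sigma_\nu^2\,\ud q_\nu$, where
\begin{equation}\label{sigma}
\sigma_\nu(w)^2:=\frac1{wq_\nu'(w)}-\frac1{q_\nu(w)(1-q_\nu(w))}
=\frac{\Var_\nu(t^2\chi)}{\int\chi\,\ud\nu\,\int t^2\chi\,\ud\nu\,\int t^2\chi^2\,\ud\nu}>0 .
\end{equation}
Thus $r_\nu$ is an increasing bijection from $(0,\infty)$ onto $(a_\nu,b_\nu)$. The law $\mu^\nu$ is the radial probability measure such that
$$\mu^\nu(\{|z|\le r_\nu(w)\})=q_\nu(w)\qquad(w>0).$$
It has mass $\nu(\{0\})$ at the origin, and its density in the open ring is
\begin{equation}\label{density}
\rho_\nu(z)=\frac1{\pi|z|^2\sigma_\nu(w)^2}\qquad\text{for }|z|=r_\nu(w).
\end{equation}

\subsection{Local law at all points and all scales}
For $f\in\mathcal C_c^2(\C)$, let
$$\cN(f):=\sum_{i=1}^Nf(\lam_i)-N\int f\,\ud\mu^T .$$

\begin{Th}[Uniform Local Single Ring Theorem]\label{main}
There is an absolute constant $C$ such that for every $N\ge2$, every $N\times N$ matrix $T$ and every real $f\in\mathcal C_c^2(\C)$:
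\begin{itemize}
\item[(i)] $|\E\,\cN(f)|\le\frac1{2\pi}\|\Delta f\|_{L^1}$,
\smallskip
\item[(ii)] $\Var\cN(f)\le\frac12\|\nabla f\|_{L^2}^2$,
\smallskip
\item[(iii)] $\p\big(|\cN(f)|>s\|\Delta f\|_{L^1}\big)\le CN^2\e^{-2s}$ for all $s\ge0$.
\end{itemize}
\end{Th}

Parts (i) and (ii) imply \eqref{intro}. In the normalization of \cite{BG}, we get the following.

\begin{cor}\label{cor}
Let $f\in\mathcal C^2_c(\C)$ be real and let $F_{z_0,\eps}(\lam):=\eps^{-2}f((\lam-z_0)/\eps)$.
\begin{itemize}
\item[(a)] For all $T$, all $z_0\in\C$ and all $\eps>0$,
$$\bigg\|\int F_{z_0,\eps}\,\ud\mu_A-\int F_{z_0,\eps}\,\ud\mu^T\bigg\|_{L^2(\p)}\le\frac{\|\Delta f\|_{L^1}+\|\nabla f\|_{L^2}}{N\eps^2}.$$
\item[(b)] If $\nu_T\to\nu$ weakly, $a_\nu<|z_0|<b_\nu$ and $N^{-1/2}\ll\eps_N\ll1$, then
$$\int F_{z_0,\eps_N}\,\ud\mu_A-\int F_{z_0,\eps_N}\,\ud\mu^\nu\longrightarrow0\qquad\text{in }L^2(\p).$$
\end{itemize}
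\end{cor}

\begin{rmk}
Part (b) contains the main theorem of \cite{BG}. The bulk estimate of \cite{BES} reads $|\cN(f)|\le N^\epsilon\|\Delta f\|_{L^1}$ with probability $1-N^{-D}$. Part (iii) of the theorem gives it in the whole plane, with $O(\log N)$ in place of $N^\epsilon$.
\end{rmk}

\begin{rmk}
The scale and the order of the error are optimal. Indeed, for $\eps_N=cN^{-1/2}$ and $f\neq0$, Theorem \ref{univ} below shows that the difference in (b) has a non-constant limit in law. We do not claim that the numerical constants are optimal. In (ii), the natural candidate is the Gaussian free field constant $\frac1{4\pi}$ of \cite{RiV}, and we obtain it for all Fourier modes except the radial one. We do not know whether the factor $N^2$ in (iii) can be dropped at the price of a stronger norm of $f$. Unlike \cite{BES}, we do not treat the orthogonal group.
\end{rmk}

Theorem \ref{main} leaves room for a bounded number of outliers. The next bound excludes them at distances $\gg\|T\|\sqrt{\log N/N}$ from the outer edge. The distance obtained in \cite{BG15}, for bounded $T$, is $N^{-1/6}\log N$. For invertible $T$, the bound can be applied to $A^{-1}$ to treat the inner edge.

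\begin{propo}\label{radius}
For all $T\ne0$ and $s>0$, we have $\p(\max_i|\lam_i|>b_T+s)\le N\e^{-(N-1)s^2/\|T\|^2}$.
\end{propo}

\subsection{The log-determinant}
Parts (i) and (iii) of Theorem \ref{main} come from pointwise estimates on
$$X(z):=\log|\det(A-z)|-N\int\log|\lam-z|\,\ud\mu^T(\lam).$$

\begin{Th}\label{det}
There is an absolute constant $C$ such that for all $N\ge2$, all $T$ and all $z\ne0$,
$$0\le\E X(z)\le2\qquad\text{and}\qquad\E\,\e^{2|X(z)|/5}\le CN^2 .$$
\end{Th}

\subsection{Universality on the scale $N^{-1/2}$}
For an interval $I\subset\R$, define
$$K_I(\zeta,\zeta'):=\frac1\pi\,\e^{\zeta\overline{\zeta'}-(|\zeta|^2+|\zeta'|^2)/2}\int_I\e^{-(\xi-\zeta-\overline{\zeta'})^2/2}\frac{\ud\xi}{\sqrt{2\pi}} .$$
For $I=\R$ the last integral is $1$ and $K_I$ is the bulk Ginibre kernel. For a half-line it is a complementary error function and $K_I$ is the edge Ginibre kernel.

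\begin{Th}[Bulk and edge universality]\label{univ}
Suppose that $\nu_T$ tends weakly to a probability measure $\nu$ which is not a Dirac mass. Let $z_N\in\C$, $\sigma>0$ and $I$ be as in one of the following cases.
\begin{itemize}
\item[(B)] \emph{Bulk:} $|z_N|\to r_\nu(w_0)$ for some $w_0\in(0,\infty)$, \ $\sigma=\sigma_\nu(w_0)$, \ $I=\R$.
\item[(O)] \emph{Outer edge:} $\sup_N\|T\|<\infty$, \ $|z_N|=b_T$, \ $\sigma^2=b_\nu^{-4}\int t^4\ud\nu-1$, \ $I=(-\infty,0)$.
\item[(I)] \emph{Inner edge:} $\sup_N\|T^{-1}\|<\infty$, \ $|z_N|=a_T$, \ $\sigma^2=a_\nu^{4}\int t^{-4}\ud\nu-1$, \ $I=(0,\infty)$.
\end{itemize}
Set $\hat\lam_i:=\frac{\sqrt N}\sigma\big(\frac{\lam_i}{z_N}-1\big)$. Then for all $n\ge1$ and $\phi\in\mathcal C_c(\C^n)$,
\begin{equation}\label{univeq}
\E\sum_{i_1,\ldots,i_n\ \mathrm{distinct}}\phi(\hat\lam_{i_1},\ldots,\hat\lam_{i_n})\longrightarrow\int_{\C^n}\phi(\zeta)\det\big[K_I(\zeta_p,\zeta_q)\big]_{p,q=1}^n\prod_p\ud^2\zeta_p .
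\end{equation}
\end{Th}

The limiting correlation functions are bounded by $\pi^{-n}$, so the method of moments shows that $\sum_i\delta_{\hat\lam_i}$ converges in law to the determinantal process with kernel $K_I$.

\section{Statement and proof of Proposition \ref{key}}\label{sec:key}

By invariance of the Haar measure, we suppose from now on that $T=\diag(\sqrt{x_i})$. We call $T$ \emph{generic} if the $x_i$ are positive and pairwise distinct. In this section $T$ is generic.

Write $A=QR$, with $Q$ unitary and $R$ upper triangular with positive diagonal. For each \emph{label} $k\in\{0,\ldots,N-1\}$, set
$$y_k:=\log R_{N-k,N-k}^2,\qquad F_k(u):=\p(y_k>u),\qquad\Phi(\al,k):=\E\,\e^{(\al-k)y_k}.$$
The $y_k$ are bounded, and $\exp(y_k+\cdots+y_{N-1})$ is the upper left minor of size $N-k$ of $A^*A=V^*T^2V$. In particular, if $\bv=(v_i)$ is the first column of $V$,
\begin{equation}\label{sumy}
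\sum_ky_k=\sum_i\log x_i,\qquad \e^{y_{N-1}}=Y:=\sum_ix_i|v_i|^2 .
\end{equation}
The Gelfand--Naimark formula (\cite{GN}; see also \cite[Chap.~IV]{Hel} or \cite[Sect.~2]{KK}) states that for pairwise distinct $\al_0,\ldots,\al_{N-1}\in\R$,
\begin{equation}\label{GN}
\E\exp\sum_k(\al_k-k)y_k=\frac{\det[x_i^{\al_k}]_{i,k}}{\det[x_i^k]_{i,k}}\cdot\frac{\cV(0,\ldots,N-1)}{\cV(\al_0,\ldots,\al_{N-1})}.
\end{equation}

We need some auxiliary variables, independent of $A$. Let $\vfi_0,\ldots,\vfi_{N-1}$ be independent and uniform on $(-\pi,\pi]$, and put $Z_k:=\e^{y_k/2+\ii\vfi_k}$. Let $L_1,\ldots,L_N$ be independent logistic variables, i.e.\ $\p(L_i\le\theta)=\e^\theta/(1+\e^\theta)$. Denote by
$$\ell_0\le\cdots\le\ell_{N-1}\qquad\text{and}\qquad\omega_0\le\cdots\le\omega_{N-1}$$
the increasing rearrangements of $(L_i)_i$ and of $(L_i+\log x_i)_i$.

\begin{propo}\label{key}
\begin{itemize}
\item[(a)] The measure $D(\ud y):=\e^{-\sum_kky_k}\,\p\big((y_0,\ldots,y_{N-1})\in\ud y\big)$ is invariant under permutations of the coordinates.
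\item[(b)] The multisets $\{\log|\lam_i|^2\}$ and $\{y_k\}$ have the same law. For $n\le N$ and $\phi$ continuous on $(\C\setminus\{0\})^n$,
\begin{equation}\label{corr}
\E\sum_{i_1,\ldots,i_n\ \mathrm{distinct}}\!\!\phi(\lam_{i_1},\ldots,\lam_{i_n})=\sum_{k_1,\ldots,k_n\ \mathrm{distinct}}\!\!\E\Big[\phi(Z_{k_1},\ldots,Z_{k_n})\det\big[Z_{k_p}^{k_q-k_p}\big]_{p,q}\Big].
\end{equation}
\item[(c)] If the labels $k_1,\ldots,k_n$ and the reals $\al_1,\ldots,\al_n$ are $2n$ distinct numbers, then
$$\E\exp\sum_p(\al_p-k_p)y_{k_p}=\det\bigg[\frac{\Phi(\al_p,k_q)}{\al_p-k_q}\bigg]_{p,q}\bigg/\det\bigg[\frac1{\al_p-k_q}\bigg]_{p,q}.$$
\item[(d)] For $-1<\al<N$, we have $\Phi(\al,k)=\sum_ic_{k,i}J_i(\al)$, where
$$c_{k,i}:=\frac{x_i\,e_{N-1-k}(x^{(i)})}{\binom{N-1}k},\qquad J_i(\al):=\frac1{N\,\mathrm B(\al+1,N-\al)}\int_0^\infty\frac{w^\al\,\ud w}{(w+x_i)\prod_j(w+x_j)} .$$
Moreover, $y_k+\ell_k$ has the same law as $\omega_k$.
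\item[(e)] For $j<k$, $0\le s\le k-j$ and $u\in\R$,
$$F_k(u)\ge\frac{\E[\e^{sy_j};\,y_j>u]}{\E\,\e^{sy_j}},\qquad F_j(u)\le\frac{\E[\e^{-sy_k};\,y_k>u]}{\E\,\e^{-sy_k}} .$$
In particular $F_j\le F_k$.
\item[(f)] Let $C_{kj}(u,u'):=\Cov(\one_{y_k>u},\one_{y_j>u'})$. If $j\neq k$, then $C_{kj}\le0$.
\end{itemize}
\end{propo}

Parts (a) and (b) are a reformulation of results of \cite{KK}. We include the short argument because the ensembles of \cite{KK} have densities.

\begin{proof}
(a) By \eqref{GN}, the Laplace transform of $D$ is a symmetric function.

\smallskip
(b) We claim that for $F$ continuous and symmetric,
\begin{equation}\label{joint}
\E F(\lam_1,\ldots,\lam_N)=\E\Big[F(Z_0,\ldots,Z_{N-1})\,\cV(Z)\prod_kZ_k^{-k}\Big].
\end{equation}
Both sides are continuous in $T$. So it suffices to prove \eqref{joint} when $(x_i)$ is random, with a smooth density supported in a small ball. Then (a) still holds, and $A$ has a bi-unitarily invariant density $\Psi$.

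Let $H(z):=\int\Psi(\diag(z)+S)\,\ud S$, where $S$ runs over the strictly upper triangular matrices. By invariance, $H$ depends only on the $|z_j|$. The classical Jacobians of the Schur and QR decompositions show that the eigenvalues, in random order, have a density proportional to $|\cV(z)|^2H(z)$, and that $(R_{jj})_j$ has a density proportional to $H(r)\prod_jr_j^{2(N-j)+1}$. Hence, in the coordinates $z_k=\e^{y_k/2+\ii\vfi_k}$, the law of the eigenvalues is proportional to $|\cV(z)|^2D(\ud y)\,\ud\vfi$.

Now integrate $F$ and expand $\overline{\cV(z)}$. By (a), its $N!$ terms contribute equally. Since $\bar z_k^{\,k}=\e^{ky_k}z_k^{-k}$, we get \eqref{joint} up to a constant factor, and $F=1$ shows that this factor is $1$.

Finally, $\cV(Z)\prod_kZ_k^{-k}=\sum_\tau\operatorname{sgn}(\tau)\prod_kZ_k^{\tau(k)-k}$. Against a function which does not depend on $\vfi_k$, only the permutations $\tau$ fixing $k$ contribute. Both statements of (b) follow.

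\smallskip
(c) By continuity, we can suppose that no $\al_p$ is an integer. Define $M(\al,k)$ by $x_i^\al=\sum_kM(\al,k)x_i^k$ for all $i$. With $\Pi(\al):=\prod_k(\al-k)$, let $M_0(\al,k):=\frac{\Pi(\al)}{(\al-k)\Pi'(k)}$. By Lagrange interpolation, $\al^m=\sum_kM_0(\al,k)k^m$ for $0\le m<N$. Therefore \eqref{GN} gives
$$\E\exp\sum_p(\al_p-k_p)y_{k_p}=\frac{\det[M(\al_p,k_q)]_{p,q}}{\det[M_0(\al_p,k_q)]_{p,q}}.$$
For $n=1$, this says that $M=\Phi M_0$. It remains to cancel the factors $\Pi(\al_p)$ and $\Pi'(k_q)$.

\smallskip
(d) Let $g$ be bounded and measurable. Apply (a) to the cyclic permutation which moves the coordinate $k$ to the last place:
$$\E g(y_k)=\E\Big[g(y_{N-1})\,\e^{(k-N)y_{N-1}}\,\e^{y_k+\cdots+y_{N-1}}\Big].$$
Put $n:=N-k$. By the Cauchy--Binet formula, the last factor is $\sum_{|S|=n}|\det V_S|^2\prod_{i\in S}x_i$, where $V_S$ is the submatrix of $V$ with rows in $S$ and columns $1,\ldots,n$. Given $\bv$, the exterior product of the columns $2,\ldots,n$ is a unit vector of $\bigwedge^{n-1}\bv^\perp$ whose second moment matrix is scalar. The determinant $\det V_S$ is the value at this vector of a linear form with squared norm $\sum_{i\in S}|v_i|^2$. Hence
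$$\E\big[|\det V_S|^2\,\big|\,\bv\big]=\binom{N-1}{n-1}^{-1}\sum_{i\in S}|v_i|^2,$$
and we obtain
\begin{equation}\label{marginal}
\E g(y_k)=\sum_ic_{k,i}\,\E\big[|v_i|^2\,Y^{k-N}g(\log Y)\big].
\end{equation}

The vector $(|v_j|^2)_j$ is uniform on the simplex. By the aggregation property of Dirichlet laws, under the weight $N|v_i|^2$ the variable $Y$ has the law of its analogue $Y_i$ built on the $N+1$ numbers $x_1,\ldots,x_N,x_i$. By Lemma \ref{sphere} in dimension $N+1$,
$$\E(w+Y_i)^{-N-1}=\frac1{(w+x_i)\prod_j(w+x_j)}.$$
Integration against $w^\al\ud w$ gives $\E[|v_i|^2Y^{\al-N}]=J_i(\al)$. With \eqref{marginal}, this proves the formula for $\Phi$. Since $N\binom{N-1}k=1/\mathrm B(k+1,N-k)$, it can be rewritten as
$$\Phi(\al,k)\,\frac{\mathrm B(\al+1,N-\al)}{\mathrm B(k+1,N-k)}=\int_0^\infty w^{\al-k}\sum_i\frac{x_i}{(w+x_i)^2}\,\frac{w^ke_{N-1-k}(x^{(i)})}{\prod_{j\ne i}(w+x_j)}\,\ud w .$$
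As $\p(x_i\e^{L_i}\le w)=w/(w+x_i)$, the sum over $i$ is the density of $\e^{\omega_k}$. The quotient of Beta functions is $\E\,\e^{(\al-k)\ell_k}$. So $y_k+\ell_k$ and $\omega_k$ have the same Laplace transform near $0$.

\smallskip
(e) Let $\beta_i$ be the density of $Y_i$. By \eqref{marginal}, $y_k$ has density $\e^{ky}\psi_k(y)$, where
$$\psi_k(y):=N^{-1}\e^{(1-N)y}\sum_ic_{k,i}\,\beta_i(\e^y).$$
Lemma \ref{TP} and the Cauchy--Binet formula for $2\times2$ determinants give
\begin{equation}\label{W}
W(u,u'):=\psi_k(u)\psi_j(u')-\psi_j(u)\psi_k(u')\ge0\qquad\text{for }k>j,\ u>u'.
\end{equation}
Thus $\e^{(k-j-s)y}\psi_k(y)/\psi_j(y)$ is nondecreasing on $(\log\min x_i,\log\max x_i)$. In each inequality of (e), this function is proportional to the likelihood ratio of the two laws being compared. A monotone likelihood ratio implies stochastic domination, which proves (e).

\smallskip
(f) We can suppose that $k>j$. For $n=2$, part (c) rearranges into
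$$\Cov\big(\e^{(\al-k)y_k},\e^{(\al'-j)y_j}\big)=(\al-k)(\al'-j)\,\frac{\Phi(\al,k)\Phi(\al',j)-\Phi(\al,j)\Phi(\al',k)}{(k-j)(\al'-\al)} .$$
On the other hand, for $g,\tilde g$ of class $\mathcal C^1$, Hoeffding's identity reads
\begin{equation}\label{hoeffding}
\Cov(g(y_k),\tilde g(y_j))=\iint g'(u)\,\tilde g'(u')\,C_{kj}(u,u')\,\ud u\,\ud u' .
\end{equation}
The function $\widetilde C(u,u'):=\e^{-ku-ju'}C_{kj}(u,u')$ is continuous and compactly supported, and the two formulas give
$$(k-j)(\al'-\al)\iint\e^{\al u+\al'u'}\,\widetilde C(u,u')\,\ud u\,\ud u'=\iint\e^{\al u+\al'u'}\,W(u,u')\,\ud u\,\ud u'.$$
Hence $(k-j)(\partial_u-\partial_{u'})\widetilde C=W$ in the sense of distributions. By \eqref{W} and the antisymmetry of $W$, each function $t\mapsto\widetilde C(u+t,u-t)$ is nonincreasing for $t<0$ and nondecreasing for $t>0$. It vanishes for large $|t|$, so it is nonpositive.
\end{proof}

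\section{Proof of Theorem \ref{det} (Log-determinant)}\label{sec:det}

By Lemma \ref{potential}, if $u=\log|z|^2$, then
\begin{equation}\label{h0}
2N\int\log|\lam-z|\,\ud\mu^T(\lam)=h_0(u):=\max_{0\le p\le1}\sum_i\log\big((1-p)x_i+p\,\e^u\big).
\end{equation}

\subsection{A covariance bound}
The following lemma will be used both for the mean and for the variance.

\begin{lem}\label{gamma}
Let $T$ be generic and $\gamma_k(u):=\Cov(y_k,\one_{y_k>u})$. Then $\sum_k\gamma_k(u)\le\pi$ for all $u\in\R$.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{kappa}
\E\,\e^{y_k/2}\;\E\,\e^{-y_k/2}\le\pi^2/4 .
\end{equation}
By Proposition \ref{key}(d) and since $\E\,\e^{\ell_k/2}\,\E\,\e^{-\ell_k/2}\ge1$, it suffices to prove this bound for $\omega_k$. Let $K:=\#\{i: L_i+\log x_i\le\theta\}$, so that $G(\theta):=\p(\omega_k\le\theta)=\p(K>k)$. The probability $\p(K=n)$ is proportional to $e_{N-n}(x)\e^{n\theta}$. Hence, with $K'$ an independent copy of $K$,
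$$G'(\theta)=\Cov(K,\one_{K>k})=\E[K-K';\,K>k\ge K']\ge G(\theta)(1-G(\theta)).$$
So the derivative of $\log\frac G{1-G}$ is at least $1$. This means that $\omega_k$ has the law of a $1$-Lipschitz function of $L_1$. With $\omega_k'$ an independent copy of $\omega_k$, we get
$$\E\,\e^{\omega_k/2}\,\E\,\e^{-\omega_k/2}=\E\cosh\tfrac{\omega_k-\omega_k'}2\le\E\cosh\tfrac{L_1-L_2}2=\pi^2/4,$$
because $\E\,\e^{sL_1}=\pi s/\sin(\pi s)$. This proves \eqref{kappa}.

Set $F_{-1}:=0$ and $F_N:=1$. Let $y,y'$ be independent copies of $y_k$ and $\mathcal E:=\{y>u\ge y'\}$, so that $\gamma_k(u)=\E[y-y';\mathcal E]$. Proposition \ref{key}(e) with $s=1/2$ gives
$$F_{k+1}(u)-F_k(u)\ge\frac{\E[\e^{y/2}-\e^{y'/2};\mathcal E]}{\E\,\e^{y/2}},\qquad F_k(u)-F_{k-1}(u)\ge\frac{\E[\e^{-y'/2}-\e^{-y/2};\mathcal E]}{\E\,\e^{-y/2}} .$$
(The inequalities involving $F_N$ or $F_{-1}$ only say that a probability lies in $[0,1]$.) The product of the two integrands is $4\sinh^2\frac{y-y'}4\ge\frac{(y-y')^2}4$. By the Cauchy--Schwarz inequality and \eqref{kappa},
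$$\gamma_k\le\pi\sqrt{(F_{k+1}-F_k)(F_k-F_{k-1})}\le\frac\pi2\,(F_{k+1}-F_{k-1}).$$
The sum over $k$ of the right-hand side telescopes and is at most $\pi$.
\end{proof}

\subsection{The mean}
The law of $A$ is invariant under multiplication by $\e^{\ii t}$. So, by Jensen's formula,
$$h(u):=2\,\E\log|\det(A-z)|=\E\sum_i\max(\log|\lam_i|^2,u).$$
We must prove that $0\le h(u)-h_0(u)\le4$. Both $h(u)$ and $h_0(u)$ are continuous in $T$, so we suppose $T$ generic. Then $h(u)=\sum_k\E\max(y_k,u)$ by Proposition \ref{key}(b). Put
\begin{equation}\label{Lambda}
\Lambda(\theta):=\sum_i\log(x_i+\e^\theta),\qquad\Lambda_0(\theta):=N\log(1+\e^\theta).
\end{equation}
The substitution $\theta=u+\log\frac p{1-p}$ in \eqref{h0} shows that $h_0(u)=\sup_\theta\{\Lambda(\theta)-\Lambda_0(\theta-u)\}$. Since $\E\max(L_1,\theta)=\log(1+\e^\theta)$, we also have
$$\Lambda(\theta)=\sum_k\E\max(\omega_k,\theta),\qquad\Lambda_0(\theta)=\sum_k\E\max(\ell_k,\theta).$$

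\smallskip
$\bullet$ \emph{Lower bound.} We have $\max(y_k+\ell_k,\theta)\le\max(y_k,u)+\max(\ell_k,\theta-u)$. By Proposition \ref{key}(d), it follows that $\Lambda(\theta)\le h(u)+\Lambda_0(\theta-u)$ for all $\theta$. Hence $h_0(u)\le h(u)$.

\smallskip
$\bullet$ \emph{Upper bound.} Let $m_k:=\E y_k$. The difference $\E\max(y_k,u)-\max(m_k,u)$ equals $\E(y_k-u)_+$ if $m_k\le u$, and $\E(u-y_k)_+$ otherwise. In both cases it is at most
$$\gamma_k(u)=\E[y_k-m_k;\,y_k>u]=\E[m_k-y_k;\,y_k\le u].$$
The sequence $(m_k)$ is nondecreasing by Proposition \ref{key}(e). So, by Lemma \ref{gamma}, there is $n\in\{0,\ldots,N\}$ such that
$$h(u)\le\pi+\Sigma,\qquad\Sigma:=nu+\sum_{k\ge n}m_k .$$
If $n=0$ or $n=N$, then $\Sigma\le h_0(u)$: take $p=0$ or $p=1$ in \eqref{h0} and use \eqref{sumy}.

Suppose now that $0<n<N$. Let $p:=n/N$ and $\theta:=u+\log\frac p{1-p}$. We have $m_k=\E\omega_k-\E\ell_k$ and
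$$\sum_{k\ge n}\E\omega_k\le\Lambda(\theta)-n\theta.$$
In terms of the harmonic numbers $H_j$, we have $\E\ell_k=H_k-H_{N-1-k}$ and $\sum_{k<j}H_k=jH_j-j$. Moreover $\frac13<j(H_j-\log j-\gamma_{\rm E})<\frac12$ for $j\ge1$, where $\gamma_{\rm E}$ is Euler's constant. Hence
\begin{align*}
\sum_{k\ge n}\E\ell_k&=NH_N-nH_n-(N-n)H_{N-n}\\
&\ge-n\log p-(N-n)\log(1-p)-\tfrac23\ =\ \Lambda_0(\theta-u)-n(\theta-u)-\tfrac23 .
\end{align*}
Therefore $\Sigma\le\Lambda(\theta)-\Lambda_0(\theta-u)+\frac23\le h_0(u)+\frac23$. In all cases, $h(u)-h_0(u)\le\pi+\frac23<4$.

\subsection{The exponential moment}
Here $T$ need not be generic. Replacing $T$ by $T/|z|$ and using rotation invariance, we can take $z=1$. Then $X(1)$ has the law of
$$X:=\log|\det B|-\tfrac12h_0(0),\qquad B:=U-T.$$
The matrix $B$ is almost surely invertible.

\smallskip
$\bullet$ \emph{A positive moment.} The principal minors of $U$ are orthogonal in $L^2$, and those of size $n$ have second moment $\binom Nn^{-1}$. This gives a formula of Fyodorov and Khoruzhenko \cite{FK}:
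$$\E|\det B|^2=\sum_n\binom Nn^{-1}e_n(x)=(N+1)\int_0^1\prod_i\big((1-p)x_i+p\big)\,\ud p .$$
By \eqref{h0}, it follows that
\begin{equation}\label{pos}
\E\,\e^{2X}\le N+1.
\end{equation}

\smallskip
$\bullet$ \emph{A truncated negative moment.} Let $\bv$ be uniform on the unit sphere of $\C^N$ and independent of $U$. Let $\Gamma:=\max(1,\|B^{-1}\|)$. Since $\min(1,\|B\bv\|)\ge1/\Gamma$, Lemma \ref{sphere} gives
$$\E\big[\Gamma^{-2}|\det B|^{-2}\big]\le\E\min\big(\|B\bv\|^{2-2N},\|B\bv\|^{-2N}\big).$$
Given $\bv$, the vector $U\bv$ is uniform on the unit sphere of $\R^{2N}$. Let $\varrho:=\|T\bv\|$. The spherical means of the Newton and Poisson kernels are
$$\E\big[\|B\bv\|^{2-2N}\,\big|\,\bv\big]=\max(1,\varrho^2)^{1-N},\qquad\E\big[\|B\bv\|^{-2N}\,\big|\,\bv\big]=\frac{\varrho^{2-2N}}{\varrho^2-1}\quad(\varrho>1).$$
We use the first formula if $\varrho^2\le2$ and the second one otherwise. In both cases the conditional expectation of the minimum is at most
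$$2\max(1,\varrho^2)^{-N}\le2\big((1-p)\varrho^2+p\big)^{-N}\qquad(0\le p\le1).$$
Take the optimal $p$ in \eqref{h0} and apply Lemma \ref{sphere} to the matrix $((1-p)T^2+p)^{1/2}$. We get
\begin{equation}\label{neg}
\E\big[\Gamma^{-2}\e^{-2X}\big]\le2 .
\end{equation}

\smallskip
$\bullet$ \emph{Removing the truncation.} A polynomial bound on a small moment of $\Gamma$ follows from \cite{RV}. To have explicit exponents, we use rank-one averaging, in the spirit of \cite{AM}. Let $G:=(1-TU^*)^{-1}$, so that $\|G\|=\|B^{-1}\|$. Fix a unit vector $\bu$ and let $g:=\bu^*G\bu$. Replacing $U^*$ by $U^*(1+(\e^{\ii t}-1)\bu\bu^*)$ preserves the Haar measure and changes $g$ into $g/(g-\e^{\ii t}(g-1))$. Averaging over $t$,
$$\E|\bu^*G\bu|^{1/2}\le\sup_{c\in\C}\int_0^{2\pi}|1-c\,\e^{\ii t}|^{-1/2}\frac{\ud t}{2\pi}<\infty .$$
By polarization, $\E|G_{ij}|^{1/2}\le C$ for all $i,j$, so that $\E\,\Gamma^{1/2}\le CN^2$. H\"older's inequality and \eqref{neg} give
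$$\E\,\e^{-2X/5}\le\E\big[\Gamma^{-2}\e^{-2X}\big]^{1/5}\,\E\big[\Gamma^{1/2}\big]^{4/5}\le CN^{2}.$$
Together with \eqref{pos}, this concludes the proof of Theorem \ref{det}.\qed

\section{Proof of Theorem \ref{main} (Uniform Local Single Ring Theorem)}\label{sec:local}

\subsection{Proof of (i) and (iii)}
We can suppose $f\ne0$. We have
$$\cN(f)=\frac1{2\pi}\int\Delta f(z)\,X(z)\,\ud^2z .$$
Since $\int\Delta f=0$ and $|\E X(z)-1|\le1$, part (i) follows. Next, apply Jensen's inequality to the probability measure $|\Delta f(z)|\ud^2z/\|\Delta f\|_{L^1}$. With Theorem \ref{det}, we get
$$\E\exp\bigg(\frac{4\pi}5\,\frac{|\cN(f)|}{\|\Delta f\|_{L^1}}\bigg)\le\sup_{z\neq0}\E\,\e^{2|X(z)|/5}\le CN^2.$$
As $4\pi/5\ge2$, part (iii) follows from Markov's inequality.

\subsection{Proof of (ii)}
By continuity, we suppose $T$ generic. For $m\in\mathbb Z$, let $g_m(y)$ be the $m$-th Fourier coefficient of $\vfi\mapsto f(\e^{y/2+\ii\vfi})$, and put
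$$S_m:=\sum_ig_m(\log|\lam_i|^2)\,\e^{\ii m\arg\lam_i},\qquad\mathsf e_m:=|g_m'|^2+\frac{m^2}4|g_m|^2 .$$
The $S_m$ are the Fourier coefficients of the stationary process $t\mapsto\sum_if(\e^{\ii t}\lam_i)$. So, by Parseval's identity,
$$\Var\cN(f)=\Var S_0+\sum_{m\ne0}\E|S_m|^2,\qquad\|\nabla f\|_{L^2}^2=4\pi\sum_{m}\int_\R\mathsf e_m .$$
It therefore suffices to prove the two lemmas below.

\begin{lem}
We have $\Var S_0\le2\pi\int_\R\mathsf e_0$.
\end{lem}

\begin{proof}
By Proposition \ref{key}(b), $S_0$ has the law of $\sum_kg_0(y_k)$. Use \eqref{hoeffding}, the inequality $2|g_0'(u)g_0'(u')|\le g_0'(u)^2+g_0'(u')^2$ and the symmetry $C_{kj}(u,u')=C_{jk}(u',u)$. This gives
$$\Var S_0\le\int g_0'(u)^2\sum_{k,j}\int|C_{kj}(u,u')|\,\ud u'\,\ud u .$$
We have $\int C_{kj}(u,u')\,\ud u'=\Cov(\one_{y_k>u},y_j)$. By \eqref{sumy}, the sum of these covariances over $j$ is $0$. Since $C_{kk}\ge0$, and $C_{kj}\le0$ for $j\ne k$ by Proposition \ref{key}(f), we deduce that
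$$\sum_j\int|C_{kj}(u,u')|\,\ud u'=2\gamma_k(u).$$
Lemma \ref{gamma} concludes the proof.
\end{proof}

\begin{lem}
For $m\ne0$, we have $\E|S_m|^2\le\int_\R\mathsf e_m$.
\end{lem}

\begin{proof}
As $S_{-m}=\overline{S_m}$, we suppose $m\ge1$. Write $g=g_m$ and $\kappa=m/2$. Apply \eqref{corr} with $n=1$ and $n=2$. After integration over the angles, the only pairs left are those of the form $(j+m,j)$:
$$\E|S_m|^2=\sum_k\E|g(y_k)|^2-\sum_{j<N-m}\E\Big[g(y_{j+m})\,\overline{g(y_j)}\,\e^{-\kappa(y_{j+m}-y_j)}\Big].$$
Here and below, all sums run over labels. By Proposition \ref{key}(a), the law of $(y_{j+m},y_j)$ has the form $\e^{\kappa(y-y')}\pi_j(\ud y,\ud y')$ with $\pi_j$ symmetric. Splitting each term of the first sum into two halves, we get
\begin{equation}\label{split}
\E|S_m|^2=\sum_{j<N-m}Q_j+\frac12\sum_{k<m}\E|g(y_k)|^2+\frac12\sum_{k\ge N-m}\E|g(y_k)|^2,
\end{equation}
where
$$Q_j:=\int_{y>y'}\Big\{\big(|g(y)|^2+|g(y')|^2\big)\cosh\kappa(y-y')-2\real g(y)\overline{g(y')}\Big\}\,\pi_j(\ud y,\ud y').$$

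Among the functions with prescribed values at $y'$ and $y$, the energy $\int_{y'}^y(|g'|^2+\kappa^2|g|^2)$ is minimized by the solution of $g''=\kappa^2g$. The minimum is the expression in braces multiplied by $\kappa/\sinh\kappa(y-y')$. Hence
\begin{align*}
Q_j&\le\frac1m\int_\R\mathsf e_m(u)\int_{y>u\ge y'}2\sinh\kappa(y-y')\,\pi_j(\ud y,\ud y')\,\ud u\\
&=\frac1m\int_\R\mathsf e_m(u)\,\big\{\p(y_{j+m}>u\ge y_j)-\p(y_j>u\ge y_{j+m})\big\}\,\ud u\\
&=\frac1m\int_\R\mathsf e_m\,(F_{j+m}-F_j).
\end{align*}
Next, $g$ tends to $0$ at $\pm\infty$ and $|gg'|\le\mathsf e_m/m$. So $\frac12|g(y)|^2$ is bounded both by $\frac1m\int_{-\infty}^y\mathsf e_m$ and by $\frac1m\int_y^\infty\mathsf e_m$. We use the first bound in the second sum of \eqref{split} and the second bound in the third sum:
$$\E|S_m|^2\le\frac1m\int_\R\mathsf e_m\,\bigg\{\sum_{j<N-m}(F_{j+m}-F_j)+\sum_{k<m}F_k+\sum_{k\ge N-m}(1-F_k)\bigg\}.$$
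All the $F_k$ cancel, and the expression in braces equals $\min(m,N)$.
\end{proof}

\subsection{Proofs of Corollary \ref{cor} and Proposition \ref{radius}}
Part (a) of the corollary is \eqref{intro} for the function $f((\cdot-z_0)/\eps)$. For (b), note that $q_T\to q_\nu$ and $q_T'\to q_\nu'$ locally uniformly on $(0,\infty)$. By \eqref{sigma} and \eqref{density}, $\rho_T\to\rho_\nu$ uniformly near $z_0$. Hence $\int F_{z_0,\eps_N}\ud(\mu^T-\mu^\nu)\to0$, and (b) follows from (a).

For the proposition, we can suppose $T$ generic, because the probability to be bounded is lower semicontinuous in $T$. By Proposition \ref{key}(b), (e) and \eqref{sumy},
$$\p\big(\max_i|\lam_i|>r\big)\le\sum_kF_k(\log r^2)\le N\,\p(\|T\bv\|>r).$$
The function $\bv\mapsto\|T\bv\|$ is $\|T\|$-Lipschitz on the unit sphere of $\R^{2N}$, and its mean is at most $b_T$. Concentration on this sphere \cite[Chap.~2]{Led} gives $\p(\|T\bv\|>b_T+s)\le\e^{-(N-1)s^2/\|T\|^2}$.\qed

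\section{Proof of Theorem \ref{univ} (Bulk and edge universality)}\label{sec:univ}

\subsection{Reductions}
We use the coordinates $\frac{\sqrt N}\sigma\log(\lam_i/z_N)$, with the principal logarithm. In these coordinates, $\phi$ becomes a sequence $\phi_N$ of continuous functions, supported in a fixed compact set, with $\phi_N\to\phi$ uniformly. We prove \eqref{univeq} in the new coordinates for any such sequence.

Passing from $A$ to $A^{-1}=V^*T^{-1}U^*$ changes the sign of the coordinates and turns case (I) into case (O). So we only treat (B) and (O). For each $N$, the left-hand side of \eqref{univeq} is continuous in $(T,z_N)$, so we can suppose $T$ generic. Replacing $T$ by $T/|z_N|$, and $\nu$ by the corresponding dilation, does not change $\sigma$. So we can also suppose $z_N=1$.

For $\al\in(0,N)$, define $w_\al$ by $Nq_T(w_\al)=\al$. Let $k_*:=N\mu^T(\{|z|\le1\})$. In case (B), $r_T(w_{k_*})=1$ for large $N$. In case (O), $k_*=N$ and $r_T(w_\al)\to1$ as $\al\uparrow N$. Uniformly for $\al\in(0,N)$ with $\al-k_*=O(\sqrt N)$, we have $w_\al\to w_0$ in case (B) and $w_\al\to\infty$ in case (O). In both cases, the last expression in \eqref{sigma} shows that, with the same uniformity,
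\begin{equation}\label{sigmaconv}
\sigma_T(w_\al)\longrightarrow\sigma .
\end{equation}
We write $\al\rightsquigarrow\eta$ when a sequence $\al=\al_N$ satisfies $\sigma(\al-k_*)/\sqrt N\to\eta$.

\subsection{Gaussian limit of the $y_k$}

\begin{lem}\label{laplace}
Let $\xi,\eta\in I$. If $k\rightsquigarrow\xi$ is a sequence of labels and $\al\rightsquigarrow\eta$, then $\Phi(\al,k)\to\e^{(\eta^2-\xi^2)/2}$.
\end{lem}

\begin{proof}
Recall that $\Phi(k,k)=1$ and $c_{k,i}>0$. By Proposition \ref{key}(d), it suffices to show that $J_i(\al)/J_i(k)$ has the stated limit, uniformly in $i$. With the notation \eqref{Lambda},
$$NJ_i(\al)=\int_\R\e^{\al\theta-\Lambda(\theta)}\frac{\e^\theta}{\e^\theta+x_i}\,\ud\theta\bigg/\int_\R\e^{\al\theta-\Lambda_0(\theta)}\frac{\e^\theta}{\e^\theta+1}\,\ud\theta .$$
Put $q:=\al/N$. The two exponents are concave, with maxima at $\theta_\al:=\log w_\al$ and at $\log\frac q{1-q}$. At these points,
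$$\Lambda''=Nw_\al q_T'(w_\al)=\frac{Nq(1-q)}{1+q(1-q)\sigma_T(w_\al)^2},\qquad\Lambda_0''=Nq(1-q).$$
Both quantities tend to infinity, since $\eta\in I$. We have $|\Lambda'''|\le\Lambda''$ everywhere. Hence $\Lambda''(\theta_\al+t)/\Lambda''(\theta_\al)$ lies in $[\e^{-|t|},\e^{|t|}]$, and
$$\Lambda(\theta_\al+t)-\Lambda(\theta_\al)-\al t\ge\tfrac13\Lambda''(\theta_\al)\min(t^2,|t|).$$
The same holds for $\Lambda_0$. Moreover, $\theta\mapsto\log\frac{\e^\theta}{\e^\theta+x_i}$ is $1$-Lipschitz. So Laplace's method applies, by dominated convergence, uniformly in $i$:
$$NJ_i(\al)=(1+o(1))\;\e^{G(\al)}\,\frac{\sqrt{1+q(1-q)\sigma_T(w_\al)^2}}q\;\frac{w_\al}{w_\al+x_i},$$
where $G(\al):=\max_\theta\{\al\theta-\Lambda(\theta)\}-\max_\theta\{\al\theta-\Lambda_0(\theta)\}$. The same formula holds with $k$ in place of $\al$.

In the quotient $J_i(\al)/J_i(k)$, the factors other than $\e^G$ contribute $1+o(1)$, uniformly in $i$. Indeed, $w_\al/w_k\to1$ in case (B), while in case (O) the $x_i$ are bounded and $w_\al,w_k\to\infty$. Finally,
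$$G'(\al)=\log r_T(w_\al)^2,\qquad G''(\al)=\sigma_T(w_\al)^2/N,$$
and $G'(k_*)=0$ (as a left limit in case (O)). By \eqref{sigmaconv}, $G(\al)-G(k)\to(\eta^2-\xi^2)/2$.
\end{proof}

\begin{lem}\label{clt}
Let $\xi_1,\ldots,\xi_n\in I$ be distinct and let $k_p\rightsquigarrow\xi_p$ be labels. Then the variables $\sqrt N\,y_{k_p}/\sigma$ converge jointly in law to independent Gaussian variables with means $\xi_p$ and variance $1$.
\end{lem}

\begin{proof}
Let $s_1,\ldots,s_n$ be nonzero and small enough for the numbers $\xi_p$ and $\eta_p:=\xi_p+s_p$ to be $2n$ distinct elements of $I$. Apply Proposition \ref{key}(c) with $\al_p=k_p+s_p\sqrt N/\sigma$. The Cauchy determinant $\det[(\eta_p-\xi_q)^{-1}]$ does not vanish. So Lemma \ref{laplace} gives
$$\E\exp\sum_ps_p\frac{\sqrt N\,y_{k_p}}\sigma\longrightarrow\frac{\det\big[\e^{(\eta_p^2-\xi_q^2)/2}(\eta_p-\xi_q)^{-1}\big]}{\det[(\eta_p-\xi_q)^{-1}]}=\prod_p\e^{s_p\xi_p+s_p^2/2}.$$
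Taking $s$ at the corners of a small cube gives a uniform exponential moment. Hence the laws are tight, and every limit point has this Gaussian Laplace transform near $0$.
\end{proof}

\subsection{Conclusion}
Set $\zeta_{(k)}:=\frac{\sqrt N}\sigma(\frac{y_k}2+\ii\vfi_k)$. By \eqref{corr}, the quantity to be studied is
\begin{equation}\label{riemann}
\Big(\frac\sigma{\sqrt N}\Big)^n\sum_{k_1,\ldots,k_n\ \mathrm{distinct}}\mathcal T(k_1,\ldots,k_n),
\end{equation}
where
$$\mathcal T(k_1,\ldots,k_n):=\Big(\frac{\sqrt N}\sigma\Big)^n\,\E\Big[\phi_N(\zeta_{(k_1)},\ldots,\zeta_{(k_n)})\det\big[Z_{k_p}^{k_q-k_p}\big]_{p,q}\Big].$$

\smallskip
$\bullet$ \emph{Pointwise limit.} The variables $\im\zeta_{(k)}$ are independent of each other and of $y$. They are uniform, with density $\sigma/(2\pi\sqrt N)$. Also $Z_{k_p}^{k_q-k_p}=\exp(\zeta_{(k_p)}\,\sigma(k_q-k_p)/\sqrt N)$. So, if $k_p\rightsquigarrow\xi_p$ with distinct $\xi_p\in I$, Lemma \ref{clt} gives
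\begin{equation}\label{pointwise}
\mathcal T(k_1,\ldots,k_n)\longrightarrow\int_{\C^n}\phi(\zeta)\det\big[\e^{\zeta_p(\xi_q-\xi_p)}\big]_{p,q}\prod_p\frac{\e^{-(2\real\zeta_p-\xi_p)^2/2}}{\pi\sqrt{2\pi}}\,\ud^2\zeta_p .
\end{equation}

\smallskip
$\bullet$ \emph{Domination.} In this step $N$ is large, and the constants $C,C'$ depend neither on $N$ nor on the labels. On the support of $\phi_N$, we have $|y_{k_p}|,|\vfi_{k_p}|\le\delta:=C/\sqrt N$ for all $p$. Let $\mathcal W:=\{|y_{k_p}|\le\delta\text{ for all }p\}$. For any permutation $\tau$ of $\{1,\ldots,n\}$, Proposition \ref{key}(a) gives
$$\E\Big[\prod_p\big|Z_{k_p}^{k_{\tau(p)}-k_p}\big|^2;\,\mathcal W\Big]=\p(\mathcal W).$$
Expand the determinant, integrate over the angles and use the Cauchy--Schwarz inequality. We obtain
$$|\mathcal T(k_1,\ldots,k_n)|\le C'\,\p(\mathcal W)\le C'\prod_p\p(|y_{k_p}|\le\delta)^{1/n}.$$
Fix a sequence of labels $j\rightsquigarrow-1$. For $k>j$, Proposition \ref{key}(e) with $s=k-j$ gives
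$$\p(y_k\le\delta)\le\frac{\e^{(k-j)\delta}}{\E\,\e^{(k-j)y_j}}\le\frac{\e^{-(k-j)/\sqrt N}}{\p(y_j>\delta+N^{-1/2})}.$$
In the same way, for $k<j$,
$$\p(y_k\ge-\delta)\le\frac{\e^{-(j-k)/\sqrt N}}{\p(y_j<-\delta-N^{-1/2})}.$$
By Lemma \ref{clt}, the last two denominators are bounded below. Hence
$$|\mathcal T(k_1,\ldots,k_n)|\le C'\exp\Big(-\sum_p\frac{|k_p-j|}{n\sqrt N}\Big).$$

\smallskip
$\bullet$ \emph{The limit.} View \eqref{riemann} as the integral of a step function of the variables $\xi_p=\sigma(k_p-k_*)/\sqrt N$. By dominated convergence, it tends to the integral over $I^n$ of the right-hand side of \eqref{pointwise}. We have
$$-\tfrac12(2\real\zeta-\xi)^2-\zeta\xi=-2(\real\zeta)^2+\bar\zeta\xi-\tfrac12\xi^2.$$
Integrating the determinant column by column, we find the limiting correlation function
$$\det\bigg[\frac1\pi\,\e^{-(\real\zeta_p)^2-(\real\zeta_q)^2}\int_I\e^{(\zeta_p+\bar\zeta_q)\xi-\xi^2/2}\frac{\ud\xi}{\sqrt{2\pi}}\bigg]_{p,q}.$$
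The $(p,q)$ entry of this matrix is $\e^{\ii\real\zeta_p\im\zeta_p}K_I(\zeta_p,\zeta_q)\,\e^{-\ii\real\zeta_q\im\zeta_q}$. The phases cancel in the determinant, and the theorem is proved.\qed

\section{Appendix}

\subsection{The logarithmic potential of the single ring law}
The next lemma is a form of the Fuglede--Kadison determinant formula of Haagerup and Schultz \cite{HS}.

\begin{lem}\label{potential}
Formula \eqref{h0} holds for all $T$ and all $z\ne0$.
\end{lem}

\begin{proof}
By Jensen's formula, the left-hand side of \eqref{h0} is $N\int\max(u,\log|\lam|^2)\,\ud\mu^T(\lam)$. This settles the case where all the $x_i$ are equal. Otherwise, let $r=|z|$ and write $p=w/(w+r^2)$. The sum in \eqref{h0} becomes
$$\sum_i\log(x_i+w)-N\log(1+w\e^{-u}).$$
Its derivative in $u$ is $Np$. Its derivative in $w$ has the sign of $q_T(w)-p$, which is that of $r-r_T(w)$. So the maximum is reached at $p=\mu^T(\{|\lam|\le r\})$, also when this number is $0$ or $1$. It follows that both sides of \eqref{h0} have derivative $N\mu^T(\{|\lam|\le r\})$ in $u$. They are both equal to $Nu$ for large $u$.
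\end{proof}

\subsection{An integral over the sphere}

\begin{lem}\label{sphere}
If $B$ is an invertible $n\times n$ matrix and $\bv$ is uniform on the unit sphere of $\C^n$, then $\E\|B\bv\|^{-2n}=|\det B|^{-2}$.
\end{lem}

\begin{proof}
Compute $\int_{\C^n}\e^{-\|Bz\|^2}\ud z=\pi^n|\det B|^{-2}$ in polar coordinates.
\end{proof}

\subsection{Total positivity}
Let $T$ be generic, and let $c_{k,i}$ and $\beta_i$ be as in Section \ref{sec:key}. The $\beta_i$ are B-splines, and the inequalities below belong to the classical theory of total positivity \cite{Kar}. We give direct proofs.

\begin{lem}\label{TP}
Suppose that $x_i>x_l$.
\begin{itemize}
\item[(a)] If $k>j$, then $c_{k,i}\,c_{j,l}\ge c_{k,l}\,c_{j,i}$.
\item[(b)] The function $\beta_i/\beta_l$ is nondecreasing on $(\min_jx_j,\max_jx_j)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $d_n$ be the $n$-th elementary symmetric polynomial of the list $x$ with $x_i$ and $x_l$ removed, with $d_n=0$ outside $0\le n\le N-2$. Then $e_n(x^{(i)})=d_n+x_ld_{n-1}$. Put $n:=N-1-k<n':=N-1-j$. The difference of the two sides is a positive multiple of
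$$(x_i-x_l)(d_nd_{n'-1}-d_{n-1}d_{n'}).$$
This is nonnegative, because $(d_n)$ is log-concave by Newton's inequalities.

(b) Let $\beta$ be the density of the analogue $\widehat Y$ of $Y$ built on the $N+2$ numbers $x_1,\ldots,x_N,x_i,x_l$. Up to a constant, $\beta(t)$ is the volume of a hyperplane section of an $(N+1)$-dimensional simplex. So $\beta$ is polynomial between consecutive $x_j$, and $\gamma:=\beta^{1/N}$ is concave on its support by Brunn's theorem. For the same reason, $\beta_i$ and $\beta_l$ are positive and continuous on the open interval considered.

Separating the weight of the last number, we see that $\widehat Y-x_l$ has the law of $\Theta\,(Y_i-x_l)$, where $\Theta$ is independent of $Y_i$ and has density $(N+1)s^N$ on $[0,1]$. For $t>x_l$, this gives
$$\beta(t)=(N+1)(t-x_l)^N\int_t^\infty\frac{\beta_i(s)\,\ud s}{(s-x_l)^{N+1}},$$
and there is a symmetric formula for $t<x_l$. Differentiating, we get $(N+1)\beta_i=N\beta+(x_l-t)\beta'$. The same identity holds with $i$ and $l$ exchanged. Hence, away from the $x_j$,
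$$\frac{\beta_i}{\beta_l}=\frac{\gamma+(x_l-t)\gamma'}{\gamma+(x_i-t)\gamma'},\qquad\Big(\frac{\beta_i}{\beta_l}\Big)'=\frac{(x_l-x_i)\,\gamma\gamma''}{(\gamma+(x_i-t)\gamma')^2}\ge0 .$$
Since $\beta_i/\beta_l$ is continuous, it is nondecreasing.
\end{proof}

\end{document}
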